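# Embeddability of simplicial complexes is undecidable outside the metastable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge5$ and $k\le d$. We show that embeddability of finite $k$-complexes in $\mathbb R^d$ is decidable if and only if $2d\ge 3k+3$. This holds for piecewise linear embeddings, topological embeddings and almost embeddings. For almost embeddings it also holds when $d=4$. We give a reduction from Hilbert's tenth problem over $\mathbb Q$, which was shown to be undecidable in a 2026 preprint of OpenAI. For embeddings in codimension two we give a second proof that does not depend on that result.

## 1. Introduction

Let $\mathrm{EMBED}_{k\to d}$ be the problem of deciding whether a finite simplicial complex of dimension at most $k$ has a piecewise linear (PL) embedding in $\mathbb R^d$. We also consider *topological embeddings* (continuous injections) and *almost embeddings* (continuous maps under which disjoint simplices have disjoint images). Every PL embedding is a topological embedding, and every topological embedding is an almost embedding.

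Čadek, Krčál, Matoušek, Vokřínek and Wagner [1] found the exact dimension at which the extension problem for maps becomes undecidable. We do the same for the embedding problem.

### Previous results

- In the *metastable range* $2d\ge3k+3$, the three kinds of embeddability coincide by Weber's theorem [20]. They are decidable by Čadek, Krčál and Vokřínek [2].
- $\mathrm{EMBED}_{k\to d}$ is decidable for $d\le2$ (see [11]) and for $d=3$ [12].
- Matoušek, Tancer and Wagner [11] proved NP-hardness for $d\ge4$ and $2d<3k+3$. They proved undecidability for $d\ge5$ and $k\in\{d-1,d\}$. Almost embeddability is NP-hard in many cases [17].
- Filakovský, Wagner and Zhechev [6] announced undecidability for $8\le d\le(3k+1)/2$. Skopenkov [16] found a gap and restated the claim as a conjecture [16, Conjecture 3.2]. The argument needs a linking number to be forced to equal $\pm1$, but it is only known to be odd.
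- Karasev and Skopenkov [9] showed that every odd value occurs for almost embeddings. They asked whether almost embeddability is decidable in the same range. They also noted a route to undecidability through a Diophantine conjecture from [16]. For embeddings, that route needs in addition a stronger realization theorem.

Thus undecidability was established only in codimensions zero and one.

### New results

Write $\mathrm{H10}(\mathbb Q)$ for the problem of deciding whether an integer polynomial has a rational zero. The least $k$ outside the metastable range is $\lceil(2d-2)/3\rceil$.

**Theorem A.** Fix $d\ge4$. From an integer polynomial $\Phi$ one can compute a finite simplicial complex $K_\Phi$ of dimension $\lceil(2d-2)/3\rceil$ with the following properties.

1. If $K_\Phi$ almost embeds in $\mathbb R^d$, then $\Phi$ has a rational zero.
2. If $\Phi$ has a rational zero, then $K_\Phi$ almost embeds in $\mathbb R^d$. If moreover $d\ge5$, then $K_\Phi$ embeds piecewise linearly.

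**Theorem B.** For every $d\ge5$, both PL and topological embeddability of $(d-2)$-complexes in $\mathbb R^d$ are undecidable. This remains true for complexes obtained by attaching a single 2-cell to one fixed complex.

Neither theorem uses the undecidability of $\mathrm{H10}(\mathbb Q)$. That result is Theorem 1.1 of the preprint [13]. Combining it with Theorem A gives the classification.

**Theorem C.** Let $d\ge5$ and $k\le d$. Each of PL embeddability, topological embeddability and almost embeddability of complexes of dimension at most $k$ in $\mathbb R^d$ is decidable if and only if
$$2d\ge3k+3.$$
For almost embeddability the same holds when $d=4$.

*Proof.* If $2d\ge3k+3$, apply [20] and [2]. Otherwise $k\ge\lceil(2d-2)/3\rceil$, and Theorem A reduces $\mathrm{H10}(\mathbb Q)$ to each of the problems. Now apply [13]. ∎

For PL and topological embeddings with $k\ge d-2$, Theorem B can replace [13]. In particular, it settles these two problems for $d=5,6$ on its own.

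Theorem C proves the conjecture in [16] and answers the question in [9]. It also covers cases outside the conjectured range: the dimensions $d=5,6,7$ and the boundary line $2d=3k+2$. The only cases of $\mathrm{EMBED}_{k\to d}$ left open are $(k,d)=(2,4),(3,4),(4,4)$.

### Ideas

For Theorem A we follow [1] and [6] in encoding unknowns as degrees, here linking numbers. We use homogeneous equations, so that forcing a linking number to be odd is enough. Each equation is imposed by a connected sum of copies of $S^l\times S^l$. A solution of the equation lets this manifold bound a suitable handlebody. We can then embed it on the boundary of a neighborhood of an $l$-dimensional complex, even when $2d=3k+2$.

For Theorem B we add cells that lock the mod 2 linking numbers between a presentation complex and a skeleton of its complement. Stallings' theorem then turns embeddability into a question about a word in a group. The use of Stallings' theorem as an embedding obstruction comes from Freedman, Krushkal and Teichner [7].

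## 2. Tools

All polyhedra are compact. We use standard PL topology [15], and we write $|c|$ for the support of a chain $c$. When convenient we regard $\mathbb R^d$ as $S^d$ minus a point.

**Linking numbers.** Let $A,B$ be subcomplexes of $K$, and let $f:K\to\mathbb R^d$ satisfy $f(A)\cap f(B)=\emptyset$. Let $z$ be a $p$-cycle in $A$ and $c$ a $q$-cycle in $B$, where $p,q\ge1$ and $p+q=d-1$. The linking number $\operatorname{lk}_f(z,c)$ is the degree on $z\times c$ of the Gauss map
$$A\times B\to S^{d-1},\qquad (a,b)\mapsto \frac{f(a)-f(b)}{\|f(a)-f(b)\|}.$$
It is bilinear and depends only on the classes of $z$ in $H_p(A)$ and of $c$ in $H_q(B)$. We omit $f$ when it is an inclusion.

If a finite complex $B$ is topologically embedded in $S^d$, Alexander duality says that linking pairs $H_p(S^d\setminus B;\mathbb F_2)$ and $H_q(B;\mathbb F_2)$ perfectly.

**Lemma 1** (Segal–Spież [18, Lemmas 1.1 and 1.4], in the form given in [9]). Let $1\le p\le q$ and $p+q=d-1$. There is a complex $F$ of dimension $\max(q,p+1)$, containing disjoint subcomplexes $\mu\cong S^p$ and $\Sigma\cong S^q$, such that:

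- $F$ has a PL embedding in $\mathbb R^d$ with $\operatorname{lk}(\mu,\Sigma)=1$;
- $\operatorname{lk}_f(\mu,\Sigma)$ is odd for every almost embedding $f:F\to\mathbb R^d$.

The cited statement concerns PL almost embeddings. The continuous case follows by approximation.

**Lemma 2** (general position). Let $K=K'\cup Z'$ be a union of subcomplexes, with $K'$ PL embedded in $\mathbb R^d$. Let $V\subset\mathbb R^d$ be a PL $d$-manifold, possibly noncompact or with boundary. Suppose that $Z'$ and $K'\cap\operatorname{int}V$ have dimension at most $r$, and that the inclusion of $Z'\cap K'$ extends to a continuous map $Z'\to V$.

1. If $2r<d$, the embedding of $K'$ extends to a PL embedding of $K$.
2. If $r=2$ and $d=4$, it extends to a PL map that is injective except for finitely many double points. These lie in $\operatorname{int}V$, and their preimages are interior points of triangles of $K$.

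*Proof.* Keep $Z'\cap K'$ fixed throughout. Make the map PL, and push $Z'\setminus K'$ into $\operatorname{int}V$ using a collar. Then put it in general position with respect to itself and to $K'\cap\operatorname{int}V$ [15, Chapter 5]. ∎

## 3. Proof of Theorem A

### 3.1. Bilinear equations with two odd unknowns

**Lemma 3.** From $\Phi$ one can compute integer matrices $C^1,\dots,C^s$, with rows and columns indexed by $0,\dots,n$, such that $\Phi$ has a rational zero if and only if there are $x,y\in\mathbb Z^{n+1}$ with
$$x_0,\ y_0\ \text{odd},\qquad \sum_{i,j}C^e_{ij}x_iy_j=0\quad(1\le e\le s).\tag{1}$$

*Proof.* Let $\mathbb Z_{(2)}$ be the ring of rationals with odd denominator. We use a standard device to express nonvanishing. An element $w\in\mathbb Z_{(2)}$ is nonzero if and only if
$$wu=v^2+v+2\quad\text{for some }u,v\in\mathbb Z_{(2)}.$$
Indeed, the right side is always positive, and by Hensel's lemma it can be made divisible by any power of 2.

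Hence $\Phi(t)$ has a rational zero if and only if this equation and the polynomial equation $w^{\deg\Phi}\Phi(t/w)=0$ have a common solution in $\mathbb Z_{(2)}$. Introducing new unknowns for monomials gives an equivalent system of equations of the form
$$\sum_{i,j=0}^n c_{ij}t_it_j=0,\qquad\text{where } t_0=1.$$
Replace each of these by $\sum c_{ij}x_iy_j=0$, and add the equations $x_iy_0-x_0y_i=0$.

A solution $t$ gives a solution $x=y=Nt$ of (1), where $N$ is an odd common denominator. A solution of (1) gives the solution $t_i=x_i/x_0=y_i/y_0\in\mathbb Z_{(2)}$. ∎

### 3.2. The complex

Put
$$l=\lfloor(d-1)/3\rfloor,\qquad q=d-1-l=\lceil(2d-2)/3\rceil.$$
Then $l\ge1$, $d\ge3l+1$ and $q\ge2l\ge l+1$.

**The fixed part.** Take two copies $F_i\supset\mu_i,\Sigma_i$ $(i=1,2)$ of the complex of Lemma 1 with $p=l$. Embed them as in that lemma, inside disjoint open balls $B_i\subset\mathbb R^d$.

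Choose a point $o_i$ interior to a $q$-simplex of $\Sigma_i$, near which $F_i$ is flat. Let $m_i$ be the boundary of a small transverse $(l+1)$-disc that meets $F_i$ only at $o_i$. Orient $m_i$ so that $\operatorname{lk}(m_i,\Sigma_i)=1$. By Alexander duality there is a PL chain $E_i$ in $B_i\setminus\Sigma_i$ with $\partial E_i=m_i-\mu_i$. Set
$$L=\bigcup_{i=1,2}\bigl(F_i\cup|E_i|\cup m_i\bigr),\qquad U=\mathbb R^d\setminus(F_1\cup F_2).$$
The polyhedron $L$ has dimension $q$ and is a flat $q$-disc near each $o_i$. Also $\dim(L\cap U)\le l+1$.

**A modification when $l=1$.** In this case the $F_i$ have codimension two. Choose base paths that make $m_1,m_2$ elements of $\pi_1(U)$.

We use Casson's finger move [3]. Take an arc from the $q$-simplex containing $o_i$ back to the same simplex, with endpoints different from $o_i$ and interior disjoint from $L$. Push a thin finger of the simplex along the arc and transversally through the simplex. Relations in $\pi_1(U)$ persist, because 2-discs generically miss the arc. The linking torus at the new self-intersection adds the relation $[m_i,gm_ig^{-1}]=1$, where $g$ is the class of the arc. This class can be chosen freely.

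Make one such move on each $F_i$, along disjoint arcs, so that
$$[m_1,\,m_2m_1m_2^{-1}]=[m_2,\,m_1m_2m_1^{-1}]=1.\tag{2}$$
We keep the names $F_i,\Sigma_i,L,U$ for the results. Now $F_i$ is the image of an almost embedding of $F$, and $\Sigma_i$ is the image of a map of $S^q$. The sets $F_1$ and $F_2$ are still disjoint, $E_i$ still misses $\Sigma_i$, and the stated properties of $L$ still hold.

**The unknowns.** Take $(l+1)$-discs with boundary spheres $X_0,\dots,X_n,X_*$, and identify all their centers with $o_1$. Take $(l+1)$-discs with boundary spheres $Y_0,\dots,Y_n,Y_*$, and identify all their centers with $o_2$. Let $K_0$ be the abstract union of $L$ and these discs.

**The equations.** For each $e$, let $M_e$ be the oriented connected sum of $n+3$ copies of $S^l\times S^l$. Let $a^e_i,b^e_i$ $(0\le i\le n+2)$ be the standard generators of $\pi_l(M_e)$.

Form $Z_0$ from the disjoint union of $m_1$, $m_2$, the spheres $X_\bullet$ and $Y_\bullet$, and the manifolds $M_e$, by joining a new base point to each component by an edge. Form $Z$ by attaching $(l+1)$-cells to $Z_0$ that impose the following relations in $\pi_l$:
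$$
\begin{aligned}
&X_0=m_1+2X_*, && Y_0=m_2+2Y_*,\\
&a^e_i=X_i, && b^e_i=\textstyle\sum_jC^e_{ij}Y_j\qquad(0\le i\le n),\\
&a^e_{n+1}=m_1, && b^e_{n+1}=0,\\
&a^e_{n+2}=0, && b^e_{n+2}=m_2.
\end{aligned}\tag{3}
$$
For $l=1$, read the sums as words.

Let $K=K_0\cup Z$, glued along the spheres $m_1,m_2,X_\bullet,Y_\bullet$. Then $\dim K=q$, and $Z$ is disjoint from $F_1\cup F_2$.

The polyhedron $L$ depends only on $d$, and the attaching maps are explicit sums of standard spheres. Using simplicial mapping cones, as in [1, §6], we can therefore compute a triangulation of $K$. We choose it so that all the pieces named above are subcomplexes, including the images of the simplices of $F$.

For $d\ge5$ we set $K_\Phi=K$. For $d=4$ we make one more modification in §3.5.

### 3.3. An almost embedding gives a solution

Call a continuous map $f:K\to\mathbb R^d$ *admissible* if $f(A)\cap f(B)=\emptyset$ whenever $A,B$ are disjoint subcomplexes with $A\subset F_1\cup F_2$. Every almost embedding is admissible.

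**Proposition 4.** If $K$ has an admissible map to $\mathbb R^d$, then (1) has a solution.

*Proof.* Let $f$ be admissible. For an $l$-cycle $z$ disjoint from $\Sigma_i$, put $\xi_i(z)=\operatorname{lk}_f(z,\Sigma_i)$. Define
$$x_j=\xi_1(X_j),\qquad y_j=\xi_2(Y_j).$$
Since $Z$ misses $\Sigma_1$ and $\Sigma_2$, both $\xi_1$ and $\xi_2$ respect the relations (3).

The chain $E_i$ gives $\xi_i(m_i)=\xi_i(\mu_i)$, which is odd by Lemma 1. By the first line of (3), $x_0$ and $y_0$ are odd.

The sphere $X_j$ bounds a disc missing $\Sigma_2$, and $Y_j$ bounds a disc missing $\Sigma_1$. Hence
$$\xi_2(X_j)=\xi_1(Y_j)=0.\tag{4}$$

Fix $e$, and regard $\xi_1,\xi_2$ as classes in $H^l(M_e;\mathbb Z)$. The sets $f(M_e)$, $f(\Sigma_1)$, $f(\Sigma_2)$ are pairwise disjoint. So $f$ defines a map from $M_e\times S^q\times S^q$ to the space of triples $(p_0,p_1,p_2)$ of distinct points of $\mathbb R^d$.

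Let $\omega_{ij}\in H^{d-1}(M_e\times S^q\times S^q)$ be the pullback of the generator of $H^{d-1}(S^{d-1})$ under the direction of $p_i-p_j$. These classes satisfy the Arnold relation [4]:
$$\omega_{01}\omega_{12}+\omega_{12}\omega_{20}+\omega_{20}\omega_{01}=0.$$
The class $\omega_{12}$ comes from $H^{d-1}(S^q\times S^q)$, which is zero because $q<d-1<2q$. Hence $\omega_{01}\omega_{02}=0$.

Since $\dim M_e=2l<d-1$, the Künneth formula gives $\omega_{0i}=\pm\xi_i\times\iota_i$, where $\iota_i$ generates $H^q$ of the $i$th sphere. It follows that $\xi_1\smile\xi_2=0$ on $M_e$. In coordinates,
$$\sum_{i=0}^{n+2}\Bigl(\xi_1(a^e_i)\,\xi_2(b^e_i)+(-1)^l\,\xi_1(b^e_i)\,\xi_2(a^e_i)\Bigr)=0.$$
By (3), the terms with $i=n+1$ and $i=n+2$ vanish. By (3) and (4), the remaining terms add up to $\sum_{i,j}C^e_{ij}x_iy_j$. ∎

### 3.4. A solution gives an embedding when $d\ge7$

By a *handlebody* we mean a boundary connected sum of copies of $S^l\times D^{l+1}$.

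**Lemma 5.** Let $l\ge2$. Let $M$ be a connected sum of $g\ge2$ copies of $S^l\times S^l$, with standard basis $a_i,b_i$ $(1\le i\le g)$ of $H_l(M)$. Let $u,v\in\mathbb Z^g$ be primitive vectors with $u\cdot v=0$. Define
$$\theta:H_l(M)\to\mathbb Z^2,\qquad \theta(a_i)=(u_i,0),\quad\theta(b_i)=(0,v_i).$$
Then there is a PL identification of $M$ with the boundary of a handlebody $H$ such that $\theta$ factors through $H_l(H)$.

*Proof.* Let $A$ and $B$ be the spans of the $a_i$ and of the $b_i$. The intersection form makes them dual to each other. We first check the classical fact that every element of $GL(A)$, acting on $B$ by its inverse transpose, is induced by a PL homeomorphism of $M$.

An orientation-preserving homeomorphism of one summand, or of the sum of two summands, can be isotoped to fix a ball. It then extends over $M$. Reflecting both factors of the $i$th summand negates $a_i$ and $b_i$.

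The sum of two summands is $\partial(P\times D^l)$, where $P$ is $S^{l+1}$ minus three open balls. Fix a point $*\in\partial D^l$. The boundary spheres of $P\times\{*\}$ represent $a_1$, $a_2$ and $-a_1-a_2$. The classes $b_1,b_2$ span the kernel of the map to $H_l(P\times D^l)$.

Take an orientation-preserving homeomorphism of $P$ that exchanges the first and third boundary spheres. Its product with the identity of $D^l$ preserves both spans. It acts by $a_1\mapsto-a_1-a_2$ and $a_2\mapsto a_2$. These maps, for all ordered pairs of summands, generate $GL(A)$ together with the sign changes. This proves the fact.

Now view $u$ as a surjection $A\to\mathbb Z$, and $v$ as an element of $\operatorname{Hom}(B,\mathbb Z)=A$. Then $v$ is a primitive element of $\ker u$. Choose a basis $a'_1,\dots,a'_g$ of $A$ with
$$u(a'_1)=1,\qquad a'_2=v,\qquad a'_2,\dots,a'_g\in\ker u.$$
Let $b'_i$ be the dual basis of $B$. Then $\theta$ vanishes on all these basis elements except $a'_1$ and $b'_2$.

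By the fact above, $a'_i,b'_i$ is the standard basis for another connected sum decomposition of $M$. Fill in the sphere $a'_2$ in the second summand, and the sphere $b'_i$ in every other summand. This gives a handlebody $H$ with boundary $M$. The map $H_l(M)\to H_l(H)$ is onto, and $\theta$ vanishes on its kernel. ∎

Let $(x,y)$ solve (1). Put $x_*=(x_0-1)/2$ and $y_*=(y_0-1)/2$.

**Step 1: embedding $K_0$.** This step works for every $d\ge4$. Take a small cube centered at $o_1$ that meets $L$ in a flat $q$-disc. Its boundary minus $L$ is a $(d-1)$-manifold homotopy equivalent to $S^l$. A generating sphere of this manifold is homotopic to $m_1$ in $U$.

Since $2l<d-1$, we can embed the spheres $X_j$ disjointly in this manifold so that $X_j$ represents $x_j$ times the generator, for $j=0,\dots,n,*$. Cone them to $o_1$. The cones meet each other and $L$ only at $o_1$. Do the same with the $Y_j$ and $y_j$ at $o_2$. This embeds $K_0$, with $\dim(K_0\cap U)\le l+1$.

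Assume for the rest of this subsection that $d\ge7$, so that $l\ge2$.

**Step 2: embedding the $M_e$.** Apply Lemma 5 to $M_e$ with
$$u=(x_0,\dots,x_n,1,0),\qquad v=\bigl((C^ey)_0,\dots,(C^ey)_n,0,1\bigr).$$
These vectors are primitive, and they are orthogonal by (1). We get $M_e=\partial H_e$ and a homomorphism $H_l(H_e)\to H_l(U)$ under which
$$a^e_i\mapsto u_i[m_1],\qquad b^e_i\mapsto v_i[m_2].\tag{5}$$

The handlebody $H_e$ has a spine $W_e$ that is a wedge of $l$-spheres. Realize the homomorphism by a map $W_e\to U$. Since $2l+1<d$, we may assume that the $W_e$ are PL embedded, disjoint from each other and from $K_0$. Take disjoint regular neighborhoods $N_e\subset U\setminus K_0$ of them.

Since $d\ge2l+2$, any two PL embeddings of $W_e$ in $\mathbb R^d$ are ambient isotopic. Hence
$$N_e\cong H_e\times D^{d-2l-1}$$
by a homeomorphism that respects the spine. Embed $M_e$ as $\partial H_e\times\{0\}\subset\partial N_e$. This embedding induces (5).

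**Step 3: the remaining cells.** Let $V=U\setminus\bigcup_e\operatorname{int}N_e$. The polyhedra $F_i$ have codimension $l+1$, so $U$ is $(l-1)$-connected. The $W_e$ have codimension at least $l+2$, so $V\to U$ induces isomorphisms on $\pi_i$ for $i\le l$. Thus $V$ is simply connected and $\pi_l(V)\cong H_l(U)$.

By Step 1 and (5), all the relations (3) hold in $H_l(U)$. So our embedding extends over the remaining edges and $(l+1)$-cells of $Z$ as a continuous map into $V$.

The manifolds $M_e$ lie in $\partial V$. Therefore $K'=K_0\cup\bigcup_eM_e$ meets $\operatorname{int}V$ in dimension at most $l+1$. Since $2(l+1)<3l+1\le d$, Lemma 2 gives a PL embedding of $K$.

### 3.5. The dimensions $d=4,5,6$

Here $l=1$. Let $(x,y)$ solve (1), and embed $K_0$ as in Step 1. Map the edges of $Z_0$ that lead to $m_1,m_2,X_\bullet,Y_\bullet$ into $U$, so that the based loops $m_1,m_2$ satisfy (2) and
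$$X_j=m_1^{x_j},\qquad Y_j=m_2^{y_j}\qquad\text{in }\pi_1(U).$$

By (2), the commutator $[m_1,m_2]$ commutes with $m_1$ and $m_2$. Assign to $a^e_i,b^e_i$ the values prescribed by (3). Then
$$\prod_i[a^e_i,b^e_i]=[m_1,m_2]^{\sum_{i,j}C^e_{ij}x_iy_j}=1.$$
So the assignment is realized by a map of the surface $M_e$ to $U$, and the map extends over all of the 2-complex $Z$.

For $d=5,6$, Lemma 2 with $V=U$ gives a PL embedding of $K$.

For $d=4$, Lemma 2 gives a PL map $g:K\to\mathbb R^4$ with finitely many double points. Their preimages are interior to triangles that do not lie in $F_1\cup F_2$.

To define $K_\Phi$ for $d=4$, subdivide every triangle of $K$ not in $F_1\cup F_2$ into an annulus and a smaller triangle. Triangulate the annulus, and cone the smaller triangle from its center. Identify all these centers to a single vertex $o$. The result $K_\Phi$ is a simplicial complex, and it does not depend on $(x,y)$.

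The identification involves no point of $F_1\cup F_2$. So an almost embedding of $K_\Phi$ gives an admissible map of $K$.

Conversely, start with $g$. Reparametrize the triangles so that all preimages of double points lie inside the smaller triangles. Join the images of the centers to one point by generic arcs, which otherwise miss $g(K)$. Modify $g$ near each center by dragging the center along its arc.

This gives a map of $K_\Phi$ whose multiple points all come from the open star of $o$. Of any two disjoint simplices, at least one misses that open star. Hence the map is an almost embedding.

Together with Lemma 3 and Proposition 4, this proves Theorem A. ∎

## 4. Proof of Theorem B

### 4.1. A group

We need a form of the word problem that finite 2-groups can detect. The proof below adapts Gurevich's idea for finite semigroups [8]. A congruence subgroup of a Steinberg group over an $\mathbb F_2$-algebra is also used, for a different purpose, in [14].

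Recall that the Steinberg group $\mathrm{St}_4(R)$ of a ring $R$ has generators $x_{ij}(r)$, for $r\in R$ and distinct $i,j\in\{1,2,3,4\}$. Its relations are
$$x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad [x_{ij}(r),x_{jk}(s)]=x_{ik}(rs)\quad(i\ne k),$$
and $[x_{ij}(r),x_{km}(s)]=1$ for $j\ne k$, $i\ne m$. It maps to $GL_4(R)$ by sending the generators to elementary matrices. Krstić and McCool [10] proved that $\mathrm{St}_n(R)$ is finitely presented whenever $n\ge4$ and $R$ is a finitely presented associative ring with unit.

Fix disjoint recursively enumerable sets $\mathcal A,\mathcal B\subset\mathbb N$ that are *recursively inseparable*. This means that no decidable set contains $\mathcal A$ and misses $\mathcal B$.

**Lemma 6.** There are a finitely presented group $G$ and a computable sequence of words $w_n$ such that:

- if $n\in\mathcal A$, then $w_n=1$ in $G$;
- if $n\in\mathcal B$, then $w_n$ has nontrivial image under some homomorphism from $G$ to a finite 2-group.

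*Proof.* Take a deterministic Turing machine that halts in state $s_{\mathcal A}$ on inputs in $\mathcal A$, and in a different state $s_{\mathcal B}$ on inputs in $\mathcal B$. No instruction applies in either state.

Write a configuration as a word $h\,u\,s\,v\,h$. Here $h$ is an end marker, $s$ is the state, $u$ and $v$ are tape words, and $v$ is nonempty with its first letter scanned. The instructions give finitely many rewriting rules of the forms
$$sa\to s'b,\qquad sac\to as'c,\qquad sah\to as'\square h,\qquad csa\to s'ca,\qquad hsa\to hs'\square a,$$
where $a,b,c$ are tape letters and $\square$ is the blank. No rule decreases length. Applying a rule in either direction takes configurations to configurations.

Let $R$ be the free associative unital $\mathbb F_2$-algebra on all the letters, modulo the relation $s_{\mathcal A}=0$ and the relations $\lambda=\rho$ for all rules $\lambda\to\rho$. Let $I$ be the ideal generated by the letters. Then $R/I=\mathbb F_2$, and each $R/I^N$ is finite. Let $c_n\in I$ be the initial configuration for input $n$.

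If $n\in\mathcal A$, then $c_n$ equals a word containing $s_{\mathcal A}$. So $c_n=0$.

If $n\in\mathcal B$, let $\mathcal C$ be the set of configurations that lead to the same final configuration as $c_n$. By determinism, $\mathcal C$ is closed under the rules in both directions. None of its words contains $s_{\mathcal A}$, and none is longer than the final configuration.

Extend the indicator function of $\mathcal C$ linearly to the free algebra. By the properties just listed, it descends to $R$ and vanishes on $I^N$ for large $N$. It takes the value 1 on $c_n$. Hence $c_n\notin I^N$.

Let $G$ be the kernel of $\mathrm{St}_4(R)\to GL_4(R/I)$. It has finite index, so it is finitely presented. Put $w_n=x_{12}(c_n)\in G$. The commutator relations express $w_n$ effectively in terms of the elements $x_{ij}(\text{letter})$. Reidemeister–Schreier rewriting then expresses it in the generators of $G$.

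If $c_n=0$, then $w_n=1$. If $c_n\notin I^N$, then $w_n$ has nontrivial image under the homomorphism from $G$ to the finite 2-group $1+M_4(I/I^N)$. ∎

### 4.2. Locking a linking number

From now on, chains, homology and linking numbers have coefficients in $\mathbb F_2$.

Call a nonzero $q$-cycle $c$ a *circuit* if it is the only nonzero $q$-cycle supported in $|c|$. The circuits of a finite complex are its nonzero cycles of minimal support, and they span all cycles.

**Lemma 7.** Let $1\le p\le q$ and $p+q=d-1$. Let a PL $p$-cycle $z$, a PL $q$-circuit $c$ and a polyhedron $Q$ of dimension at most $d-2$ be pairwise disjoint in $S^d$. Suppose that $z$ bounds in $S^d\setminus Q$.

Then there is a polyhedron $J\subset S^d\setminus Q$, containing $|z|\cup|c|$ and of dimension at most $\max(q,p+1)$, such that
$$\operatorname{lk}_f(z,c)=\operatorname{lk}(z,c)$$
for every topological embedding $f:J\to\mathbb R^d$.

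*Proof.* Suppose first that $\operatorname{lk}(z,c)=0$. Then $z$ has linking number zero with every $q$-cycle of $|c|\sqcup Q$. By Alexander duality, $z=\partial u$ for a PL chain $u$ that misses $|c|\cup Q$. Take $J=|c|\cup|u|$.

Now suppose that $\operatorname{lk}(z,c)=1$. Embed the complex $F\supset\mu,\Sigma$ of Lemma 1 in a small ball that misses $|z|\cup|c|\cup Q$. Then
$$\operatorname{lk}(\mu,\Sigma)=1,\qquad\operatorname{lk}(z,\Sigma)=\operatorname{lk}(\mu,c)=0.$$

All of $|z|,|c|,\mu,\Sigma,Q$ have codimension at least two. So we can join generic points of $|c|$ and $\Sigma$ by an arc that otherwise misses them all. Thicken the arc to a PL band $D^q\times[0,1]$. Its two ends lie in open $q$-simplices of $|c|$ and $\Sigma$, and it has no other intersections with these five sets. Let $\tau$ be the boundary sphere of the band. Then $\operatorname{lk}(z,\tau)=\operatorname{lk}(\mu,\tau)=0$.

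Each of $\Sigma+\tau$, $c+\Sigma+\tau$ and $c+\tau$ is obtained from $\Sigma$ or $c$ by replacing one $q$-disc by another with the same boundary. So each is a circuit. The three pairs
$$(z,\ \Sigma+\tau),\qquad(z+\mu,\ c+\Sigma+\tau),\qquad(\mu,\ c+\tau)$$
have linking number zero, and their first members bound in $S^d\setminus Q$.

Apply the first case to each pair. Let $J$ be the union of the three resulting polyhedra with $F$, $|z|$ and $|c|$. For any embedding $f$ of $J$, the three linking numbers remain zero. Therefore
$$\operatorname{lk}_f(z,c)=\operatorname{lk}_f(z,c+\Sigma+\tau)=\operatorname{lk}_f(\mu,c+\Sigma+\tau)=\operatorname{lk}_f(\mu,\Sigma)=1,$$
where the last equality is Lemma 1. ∎

### 4.3. The construction

Fix $d\ge5$, and let $G$ be the group of Lemma 6. By a theorem of Stallings (see [5]), every finite 2-complex is homotopy equivalent to a 2-dimensional polyhedron in $\mathbb R^4$. So there is a connected triangulated 2-polyhedron $P\subset\mathbb R^{d-1}$ with $\pi_1(P)=G$. Let $\Gamma$ be its 1-skeleton, and put $P_t=P\times\{t\}\subset\mathbb R^d\subset S^d$.

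**A dual complex.** Let $W$ be the complement in $S^d$ of the interior of a regular neighborhood of $P\times[0,1]$. Triangulate $W$, and let $A$ initially be its $(d-2)$-skeleton.

As long as $A$ carries a nonzero $(d-2)$-cycle that bounds in $W$, delete one open $(d-2)$-simplex of that cycle. This changes neither $H_{d-3}(A)$ nor the image of $H_{d-2}(A)$ in $H_{d-2}(W)$.

When the process stops, $A\to W$ induces isomorphisms on $H_{d-3}$ and $H_{d-2}$. By Alexander duality, the linking pairings
$$H_p(P_0)\times H_{d-1-p}(A)\to\mathbb F_2\qquad(p=1,2)\tag{6}$$
are perfect.

**Locking the pairings.** For $p=1,2$, apply Lemma 7 with $Q=P_1$ to every simplicial $p$-cycle $z$ of $P_0$ and every $(d-1-p)$-circuit $c$ of $A$. There are finitely many such pairs. The hypotheses hold: $p\le d-1-p$, and $z$ bounds in the hyperplane $\mathbb R^{d-1}\times\{0\}$, which misses $P_1$.

Let $J$ be the union of the resulting polyhedra. It misses $P_1$ and has dimension at most $\max(d-2,3)=d-2$. Put
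$$L=A\cup P_0\cup J\cup(\Gamma\times[0,1]).$$
This is a fixed complex of dimension at most $d-2$, which we regard as lying in $\mathbb R^d$.

Represent a word $w$ in the generators of $G$ by an edge loop in $\Gamma$. Let $K_w$ be obtained from $L$ by attaching a 2-cell along $w\times\{1\}$. A triangulation of $K_w$ is computable from $w$.

**Proposition 8.**

1. If $w=1$ in $G$, then $K_w$ PL embeds in $\mathbb R^d$.
2. If $K_w$ embeds topologically in $\mathbb R^d$, then every homomorphism from $G$ to a finite 2-group kills $w$.

*Proof.* (1) The open set $V=\mathbb R^d\setminus(A\cup P_0\cup J)$ contains $P_1$, and $L\cap V$ has dimension at most 2. The attaching loop is null-homotopic in $P_1$. Since $d>4$, Lemma 2 applies.

(2) Let $f$ be a topological embedding of $K_w$, and put $\Omega=S^d\setminus f(A)$. This open set is connected, since $\dim A\le d-2$.

By the choice of $J$, the map $f$ preserves the perfect pairings (6). By Alexander duality, linking also pairs $H_p(\Omega)$ perfectly with $H_{d-1-p}(A)$. Hence
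$$f_*:H_p(P_0)\to H_p(\Omega)$$
is an isomorphism for $p=1,2$.

Let $\pi=\pi_1(\Omega)$. The natural map $H_2(\Omega)\to H_2(\pi)$ is onto. So the homomorphism $G\to\pi$ induced by $f|_{P_0}$ is an isomorphism on $H_1(\,\cdot\,;\mathbb F_2)$ and a surjection on $H_2(\,\cdot\,;\mathbb F_2)$.

Stallings' theorem [19, Theorem 3.4] says that such a homomorphism induces isomorphisms $G/G_j\cong\pi/\pi_j$ for all $j$. Here $G_1=G$ and $G_{j+1}=[G,G_j]\,G_j^2$, and the subgroups $\pi_j$ of $\pi$ are defined in the same way.

The loop $w\times\{0\}$ is null-homotopic in $K_w\setminus A$, through $\Gamma\times[0,1]$ and the attached cell. So $w$ maps to 1 in $\pi$, and therefore $w\in G_j$ for all $j$. Every homomorphism from $G$ to a finite 2-group kills some $G_j$, so it kills $w$. ∎

By Lemma 6 and Proposition 8, the complex $K_{w_n}$ PL embeds in $\mathbb R^d$ when $n\in\mathcal A$, and has no topological embedding when $n\in\mathcal B$. An algorithm for either kind of embeddability would give a decidable set that contains $\mathcal A$ and misses $\mathcal B$. No such set exists. This proves Theorem B. ∎
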